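\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\pb}{\bar p}
\newcommand{\ub}{\bar u}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\erf}{erf}

\title{The area of contact between an elastic half--space\\ and a randomly rough surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An elastic half--space is pressed with mean pressure $\pb$ against a rigid surface whose height $h$ is a stationary isotropic Gaussian field. Its equilibrium solves the obstacle problem
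$$\min\big\{(-\Delta)^{1/2}u+\pb,\ u-h\big\}=0\quad\text{in }\R^2 .$$
For smooth $h$ with root mean square slope $\sigma$, we prove that the fraction of the plane in contact is comparable to $\min\{1,\pb/\sigma\}$, with constants independent of the load and of the spectrum of $h$. In fact Persson's formula gives both the area in contact and the area out of contact up to absolute factors. The formula is not exact: under a mild decay condition on the covariance, the area is asymptotic to $\sqrt{\pi/2}\,\pb/\sigma$ as $\pb\to0$, as predicted by Bush, Gibson and Thomas. For fractal surfaces with Hurst exponent $H$, the contact set has Hausdorff dimension $1+H$. The proofs use the comparison principle approach to Thomas--Fermi energies with Riesz interaction, which here shows that the contact pressure is a log--concave function of the surface.
\end{abstract}

\tableofcontents

\section{Introduction}
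This paper concerns the problem
\begin{equation}\label{P}
p:=\pb+\Lambda u\ge0\quad\text{in }\mathcal D'(\R^2),\qquad u\ge h,\qquad \supp p\subset K:=\{u=h\},
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$, the constant $\pb>0$ is given and $h:\R^2\to\R$ is a stationary random function. Formally, \eqref{P} is the Euler--Lagrange system of the energy
\begin{equation}\label{energy}
\frac1{4\pi}\iint\frac{p(x)p(y)}{|x-y|}\,dx\,dy-\int h(x)p(x)\,dx
\end{equation}
among non--negative $p$ with spatial mean $\pb$.

The motivation comes from contact mechanics \cite{Johnson}. A linearly elastic half--space is pressed, without friction or adhesion, against the rigid graph of $h$. Then $u$ is the deformed boundary, $p$ is the pressure, $\pb$ is the load per unit area and $K$ is the contact set. We use units in which the contact modulus is $E^*=2$. The basic quantity is the relative area of contact
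$$A:=\PP(0\in K).$$
The usual explanation of Amontons' law of friction is that $A$ is proportional to the load. This is false for a single smooth bump, where Hertz's solution gives the power $2/3$, so it has to be an effect of roughness.

After the models of Archard \cite{Archard} and of Greenwood and Williamson \cite{GW}, two predictions emerged for an isotropic Gaussian surface. Both involve only its slope $\sigma:=(\E|\nabla h(0)|^2)^{1/2}$. Bush, Gibson and Thomas \cite{BGT} treated the summits of $h$ as non--interacting Hertz contacts and obtained
\begin{equation}\label{BGT}
A\sim\sqrt{\frac\pi2}\,\frac{\pb}\sigma\quad\text{as }\pb\to0 .
\end{equation}
Persson \cite{Persson} assumed that the local pressure diffuses as finer roughness is switched on, and obtained for all loads
\begin{equation}\label{Persson}
A\approx A_{\rm P}:=\erf\Big(\frac{\pb}{\sqrt2\,\sigma}\Big).
\end{equation}
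At light loads these give the values $\sqrt{2\pi}$ and $\sqrt{8/\pi}$ for the customary coefficient $2\sigma A/\pb$.

Neither derivation controls its error in \eqref{P}; see \cite{MG,DPM} for a discussion of Persson's assumptions. The difficulty is that real surfaces are rough over many decades of wavelength. For such spectra the summit models lose linearity already at very small areas \cite{CB}. Simulations give a coefficient close to $2$ \cite{HPMR,PDM}, but a logarithmic decrease of the area with the breadth of the spectrum has also been reported \cite{YAM}. The mathematical literature treats regularity for the fractional obstacle problem \cite{Silvestre} and its homogenization for small separated obstacles \cite{CM}. We are not aware of a proof of \eqref{BGT} for the interacting problem, or of either inequality in $A\asymp\min\{1,\pb/\sigma\}$ with a constant independent of the spectrum.

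Our goal is to prove these statements. In contrast with the models above,
\begin{itemize}
\item the full elastic interaction between the contacts is kept;
\item nothing is assumed on the shape of the contact patches;
\item in the main result, Theorem \ref{main}, the roughness may be distributed among the wavelengths in any way.
\end{itemize}

Let $\jb x=(1+|x|^2)^{1/2}$, and let $X$ be the Banach space of continuous functions with $h(x)=o(|x|^{1/4})$ at infinity, normed by $\|h\|=\sup_x\jb x^{-1/4}|h(x)|$. We first check that \eqref{P} is well posed on the whole plane.

\begin{theorem}\label{exist}
For every $\pb>0$ and $h\in X$, problem \eqref{P} has a unique solution $u=u_h\in X$. For every $x$, the map $h\mapsto u_h(x)$ is convex.
\end{theorem}

Now let $h$ be a centred stationary Gaussian field with covariance
$$\mathcal C(x)=\E[h(x)h(0)]=\int e^{i\xi\cdot x}\,m(d\xi).$$
Our basic assumption is
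\begin{equation}\tag{$\mathcal A$}\label{A}
m\text{ is rotation invariant},\qquad \int\jb\xi^8\,dm<\infty,\qquad \sigma^2=\int|\xi|^2\,dm>0 .
\end{equation}
The moment condition serves only to make $h$ twice differentiable. It does not enter the constants in the following theorem.

\begin{theorem}\label{main}
Assume \eqref{A}. Then for every $\pb>0$:
\begin{itemize}
\item[$(i)$] $\displaystyle\frac{\pb}{\pb+440\,\sigma}\le A\le1550\,\frac{\pb}\sigma$. In particular, $A/A_{\rm P}$ lies between two positive absolute constants;
\item[$(ii)$] $\displaystyle\frac12\,(1-A_{\rm P})\le1-A\le\frac e2\,(1-A_{\rm P})$;
\item[$(iii)$] $p$ is a function, and $\E[\,p(0)^n\mid0\in K\,]\le n!\,(\pb+440\,\sigma)^n$ for every integer $n\ge1$.
\end{itemize}
\end{theorem}

Thus the linear law has no unbounded correction, logarithmic or otherwise, in the load or in the bandwidth. The constants in $(i)$ are surely far from optimal, and we do not derive the numerical value close to $2$. For a fixed surface, however, we can identify the limit at light loads.

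\begin{theorem}\label{light}
Assume \eqref{A}, and that $\mathcal C\in L^n(\R^2)$ for some $n\in[1,\infty)$. Then \eqref{BGT} holds. In particular $A/A_{\rm P}\to\pi/2$ as $\pb\to0$.
\end{theorem}

So \eqref{Persson} is not an identity. The condition on $\mathcal C$ holds, for instance, if $m$ has a bounded density near the origin.

If the roughness continues to arbitrarily small scales, $\sigma$ may be infinite. For Hurst exponent $H$, Persson's theory predicts that the apparent area of contact at resolution $r$ is proportional to $r^{1-H}$. We confirm this exponent.

\begin{theorem}\label{fractal}
Let $0<H<1$ and assume that $m$ has a density comparable to $\jb\xi^{-2-2H}$. Then for every $\pb>0$ the set $K$ has Hausdorff dimension $1+H$ almost surely.
\end{theorem}

The closest rigorous results that we know are one--dimensional and local. They concern the set where an integrated Brownian or fractional Brownian motion touches its convex hull \cite{Sinai,Molchan}. A deterministic multiscale contact model is analysed in \cite{CDBJ}.

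Our approach comes from Greco's work \cite{Greco} on Thomas--Fermi energies with Riesz interaction. The energy \eqref{energy} is the graphene energy considered there, without the local term and restricted to non--negative densities. The idea in \cite{Greco} is to replace the density by a potential which solves a fractional equation with a comparison principle. One can then use power--type barriers, and bound the constrained minimizer by the positive part of the free one through a Kato--type inequality \cite[Lemma 3.1, Theorem 1.4]{Greco}. We apply this idea to a random external potential. The proof of Theorem \ref{main}$(i)$ runs as follows:
\begin{itemize}
\item By comparison, $p(0)$ is the positive part of a \emph{concave} function of $h$. Hence, when the law of $h$ is weighted by $p(0)$, the surface has sub--Gaussian fluctuations around a deterministic hill centred at $0$.
\item The hills centred at $0$ and at $x$ are different. This makes the correlation of $p(0)$ and $p(x)$ decay, at a rate given by the shape of the hill (Lemma \ref{decay}).
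\item Conversely, decay of this correlation forces the hill to be steep (Lemma \ref{stiff}).
\item Combined with a local bound on $p$, these two estimates determine the mean contact pressure $\pb/A$. No loss occurs in summing over the scales, because the sum is the integral of an exact derivative.
\end{itemize}
Several ingredients are classical. Bounds such as $p\le[\pb+\Lambda h]_+$ are Lewy--Stampacchia inequalities, and the proof of $(ii)$ is a version of Hopf's maximal ergodic inequality. Concentration for log--concave perturbations of Gaussian measures goes back to \cite{Prekopa,BL}. Lemma \ref{stiff} rests on the relation between contact stiffness and capacity, for which see Barber \cite{Barber}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{prel} collects the tools. Theorem \ref{exist} is proved in Section \ref{sec3}, and Section \ref{sec4} gives a pointwise formula for the pressure. Sections \ref{sec5}, \ref{sec6} and \ref{sec7} contain the proofs of Theorems \ref{main}, \ref{light} and \ref{fractal}.

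\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item $B_r(x)$ is an open disc, $B_r=B_r(0)$, $[a]_+=\max\{a,0\}$ and $\tau_xh=h(x+\cdot)$.
\item $X^2$ is the space of $C^2$ functions whose derivatives of order at most $2$ belong to $X$. Both $X$ and $X^2$ are separable, and translations act continuously on them.
\item $g=g_h:=u_h-h$ is the gap, and $p_c:=\pb/A$ is the mean pressure on $K$.
\item $c$ and $C$ are positive constants which may change from line to line.
\end{itemize}

\section{Preliminaries}\label{prel}

\subsection*{The half Laplacian}
If $\psi$ is continuous, $O(\jb\cdot^{1/2})$ and of class $C^2$ near $x$, then
\begin{equation}\label{Lam}
\Lambda\psi(x)=\frac1{4\pi}\int\frac{2\psi(x)-\psi(x+y)-\psi(x-y)}{|y|^3}\,dy .
\end{equation}
This is positive at a global maximum of a non--constant $\psi$. If $\psi$ is supported in $B_R(x_0)$ and $|\psi|+R^2|D^2\psi|\le1$, then
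\begin{equation}\label{bump}
|\Lambda\psi(x)|\le CR^{-1}\jb{(x-x_0)/R}^{-3}.
\end{equation}
Hence $\Lambda u$ is defined by duality for every continuous $u=O(\jb\cdot^{1/2})$. It is given by \eqref{Lam} where $u$ is $C^2$.

The semigroup $S_t=e^{-t\Lambda}$ is the convolution with $k_t(y)=\frac t{2\pi}(t^2+|y|^2)^{-3/2}$. We also use the probability density
\begin{equation}\label{phi}
\varphi_t(y):=\frac1t\int_0^tk_s(y)\,ds=\frac1{2\pi t}\Big(\frac1{|y|}-\frac1{\sqrt{t^2+|y|^2}}\Big).
\end{equation}
It satisfies $\varphi_t\ge ct^{-2}$ on $B_t$ and $\int_{B_r}\varphi_t\le r/t$.

Our barriers are $b_\gamma(x)=\jb x^\gamma$ with $\gamma\in\{\frac14,\frac12\}$. Their second differences with step $y$ are bounded by $C\min\{|y|^2,|y|^\gamma\}$. So, if $\delta_0=c\pb$ with a small absolute constant $c$,
\begin{equation}\label{barrier}
\delta_0|\Lambda b_\gamma|\le\pb/2,\qquad\delta_0|S_tb_\gamma-b_\gamma|\le\pb t/2 .
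\end{equation}

The Riesz potential $Iq=\frac1{2\pi|\cdot|}*q$ of a compactly supported measure satisfies $\Lambda Iq=q$. We recall the domination principle \cite[Chapter I]{Landkof}: if $q_1,q_2\ge0$ are bounded with compact support, $a\ge0$, and $Iq_1\le Iq_2+a$ on $\supp q_1$, then this inequality holds everywhere.

\subsection*{Gaussian fields}
Under \eqref{A}, the norms $\|h\|_{C^2(B_1(z))}$ are identically distributed, and they have Gaussian tails by the Sobolev embedding and Fernique's theorem. So $h\in X^2$ almost surely, by the Borel--Cantelli lemma.

Let $\mathcal H$ be the closed span in $L^2(\PP)$ of the variables $h(x)$. Its elements are the variables $h_F(0)$, where $h_F$ is obtained from $h$ by applying a Fourier multiplier $F\in L^2(m)$ with $F(-\xi)=\overline{F(\xi)}$. One has $\E h_F(0)^2=\int|F|^2dm$. For $Y\in\mathcal H$ put $f_Y(x)=\E[Yh(x)]$. We use two standard facts \cite{Bogachev}. The first is the Cameron--Martin formula
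\begin{equation}\label{CM}
\E\,G(h+f_Y)=\E\big[G(h)\,e^{Y-\E Y^2/2}\big].
\end{equation}
The second is Gaussian concentration: if $|G(h+f_Y)-G(h)|\le L(\E Y^2)^{1/2}$ for all $h$ and $Y$, then
\begin{equation}\label{conc}
\PP(|G-\E G|>s)\le2e^{-s^2/2L^2}.
\end{equation}

\begin{lemma}\label{prekopa}
Assume \eqref{A}. Let $G$ be the decreasing limit of continuous log--concave functions $G_n:X^2\times\R\to[0,\infty)$ of at most linear growth. Then $t\mapsto\E\,G(h,t)$ is log--concave.
\end{lemma}
\begin{proof}
Let $(Y_j)$ be an orthonormal basis of $\mathcal H$. The sums $h^N=\sum_{j\le N}Y_jf_{Y_j}$ converge to $h$ in $X^2$, almost surely and in mean \cite[Section 3.5]{Bogachev}. By Pr\'ekopa's theorem \cite{Prekopa}, marginals of log--concave functions in finite dimension are log--concave. So $t\mapsto\E\,G_n(h^N,t)$ is log--concave. Let $N\to\infty$ and then $n\to\infty$.
\end{proof}

\subsection*{Stationary Sobolev norms}
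For a measurable, square integrable, stationary field $a$, write $\E[a(x)a(0)]=\int e^{i\xi\cdot x}\mu_a(d\xi)$ and set $\|a\|_\pm^2=\int|\xi|^{\pm1}d\mu_a$. From \eqref{Lam} and $\int_0^\infty k_t(x)\,dt=(2\pi|x|)^{-1}$ we get
\begin{equation}\label{norms}
\|a\|_+^2=\frac1{4\pi}\int\frac{\E|a(x)-a(0)|^2}{|x|^3}\,dx,\qquad
\|a\|_-^2\le\frac1{2\pi}\int\frac{|\E[a(x)a(0)]|}{|x|}\,dx .
\end{equation}
In particular $\|\sin a\|_+\le\|a\|_+$. If $a_1,a_2$ are jointly stationary and the norms below are finite, the spectral theorem gives
\begin{equation}\label{dual}
|\E[a_1(0)a_2(0)]|\le\|a_1\|_-\|a_2\|_+ .
\end{equation}

\section{Existence of a solution}\label{sec3}
We begin with the comparison principle.

\begin{lemma}\label{comparison}
Let $h,u,v\in X$. Assume that $\Lambda u+\pb\le0$ in $\mathcal D'(\{u>h\})$, that $\Lambda v+\pb\ge0$ in $\mathcal D'(\R^2)$, and that $v\ge h$. Then $u\le v$.
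\end{lemma}
\begin{proof}
Choose a constant $M$ such that $b:=\delta_0b_{1/2}+M\ge h$. For $0<\eta<1$ let $w=u-(1-\eta)v-\eta b$. Then $w\to-\infty$ at infinity. The open set $\Omega=\{w>0\}$ is contained in $\{u>h\}$, so $\Lambda w\le-\eta\pb/2$ in $\Omega$ by \eqref{barrier}.

Suppose that $\max w>0$. For small $\varepsilon$, the mollification $w_\varepsilon$ attains its maximum at a point of the compact set $\{w\ge\frac12\max w\}\subset\Omega$. At that point $\Lambda w_\varepsilon<0$, which contradicts \eqref{Lam}. Hence $w\le0$, and we let $\eta\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{exist}}]
Uniqueness follows from Lemma \ref{comparison}. For $t>0$, iterate the monotone map $v\mapsto\max\{h,S_tv-\pb t\}$ starting from $h$. The iterates increase. By \eqref{barrier} they stay below every function $\delta b_\gamma+M\ge h$ with $0<\delta\le\delta_0$. Their limit $U_t$ satisfies $U_t=\max\{h,S_tU_t-\pb t\}$.

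We have $U_t(x)=\Phi_t(\tau_xh)$, where $\Phi_t:X\to\R$ is convex because each iterate is convex in $h$. The barrier with $\gamma=\frac12$ gives $-\|h\|\le\Phi_t(h)\le\delta_0+\|h\|^2/(4\delta_0)$. A convex function with these bounds satisfies
\begin{equation}\label{lip}
|\Phi_t(h_1)-\Phi_t(h_2)|\le C_{\pb}\,(1+\|h_1\|+\|h_2\|)\,\|h_1-h_2\| .
\end{equation}
So the functions $U_t$ are locally equicontinuous, and $U_t\to u$ locally uniformly along a sequence $t\to0$. For every small $\delta$ we have $h\le u\le\delta b_{1/4}+M_\delta$, hence $u\in X$.

The functions $\pb+(U_t-S_tU_t)/t$ are non--negative and vanish on $\{U_t>h\}$. They converge to $\pb+\Lambda u$ in $\mathcal D'$, because for a test function $\psi$ the quotients $(\psi-S_t\psi)/t$ tend to $\Lambda\psi$ and are bounded by $C\jb\cdot^{-3}$. Thus $u$ solves \eqref{P}. By uniqueness the whole family $U_t$ converges, so $h\mapsto u_h(x)$ is convex.
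\end{proof}

The map $h\mapsto u_h(0)$ inherits \eqref{lip} and the bounds on $\Phi_t$. By uniqueness, $h\mapsto u_h$ commutes with translations and rotations. For a stationary Gaussian field $h\in X$, the field $u$ is therefore stationary and has all moments. Since $\int\Lambda\psi=0$ for test functions $\psi$, it follows that
\begin{equation}\label{mean}
\E\,p(B)=\pb\,|B|\quad\text{for every Borel set }B .
\end{equation}

\section{Regularity and concavity of the pressure}\label{sec4}
So far $p$ is only a measure. The following identity recovers it from $u$.

\begin{lemma}\label{poisson}
For $h\in X$, $t>0$ and every $x\in\R^2$,
\begin{equation}\label{rep}
u(x)=S_tu(x)-\pb t+t\,(\varphi_t*p)(x).
\end{equation}
\end{lemma}
\begin{proof}
Fix $s>0$. Split $k_s(x-\cdot)$ into non--negative smooth pieces $\psi_j$ by a dyadic partition of unity at scales $2^j$, $j\ge0$. By \eqref{bump}, $\int|u\,\Lambda\psi_j|\le C2^{-3j}2^{5j/4}$. We may therefore test \eqref{P} with $\psi_j$ and sum over $j$. Since $\Lambda k_s=-\partial_sk_s$, this gives $-\partial_sS_su(x)=S_sp(x)-\pb$. Now integrate over $0<s<t$.
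\end{proof}

For $h\in X^2$ define
$$\Pi_t(h):=\pb+\Lambda h(0)-\frac{S_tg_h(0)}t=\pb+\Lambda h(0)-\frac1{2\pi}\int\frac{g_h(y)}{(t^2+|y|^2)^{3/2}}\,dy .$$
By Theorem \ref{exist}, \eqref{lip} and dominated convergence, $\Pi_t$ is \emph{concave and continuous} on $X^2$. Since $g_h\ge0$, it decreases as $t\downarrow0$ to a concave function $\Pi:X^2\to[-\infty,\infty)$.

We also put $R_t:=\Lambda-(1-S_t)/t$. The symbol of $R_t$ lies between $0$ and $|\xi|\min\{1,t|\xi|\}$, and $R_th\to0$ pointwise as $t\to0$.

\begin{proposition}\label{pressure}
Let $h\in X^2$. Then $K=\{x:\Pi(\tau_xh)\ge0\}$, and $p$ is absolutely continuous with density
\begin{equation}\label{density}
p(x)=[\Pi(\tau_xh)]_+ .
\end{equation}
With this representative, for every $x\in K$ and $t>0$ we have $p(x)=\lim_{s\to0}(\varphi_s*p)(x)$ and
\begin{equation}\label{LS}
p(x)\le\pb+\Lambda h(x),\qquad p(x)\le(\varphi_t*p)(x)+R_th(x).
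\end{equation}
\end{proposition}
\begin{proof}
If $x\notin K$, then $S_tg(x)\to g(x)>0$ and $\Pi(\tau_xh)=-\infty$. If $x\in K$, then $u(x)=h(x)$ and \eqref{rep} reads
\begin{equation}\label{PiT}
\Pi_t(\tau_xh)=(\varphi_t*p)(x)+R_th(x).
\end{equation}
Hence $(\varphi_t*p)(x)\to\Pi(\tau_xh)\in[0,\infty)$. In particular $\limsup_{t\to0}t^{-2}p(B_t(x))<\infty$ at every point of $\supp p$. So $p$ is absolutely continuous \cite[Theorem 2.12]{Mattila}, and $\varphi_t*p$ converges to its density almost everywhere. This proves \eqref{density}. The bounds \eqref{LS} follow from $\Pi\le\Pi_t$, $g\ge0$ and \eqref{PiT}.
\end{proof}

\section{Decay estimates and the area of contact}\label{sec5}
In this section we assume \eqref{A} and use the stationary representative \eqref{density}. By \eqref{LS}, $p(0)$ has all moments. By \eqref{mean}, $\E p(0)=\pb$, and so $A>0$. We introduce the weighted expectation and the pressure correlation
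$$\E_*Z:=\frac{\E[p(0)Z]}{\pb},\qquad\Gamma(|x|):=\E_*\,p(x).$$

\begin{lemma}\label{logconcave}
For every integer $n\ge1$ and every $Y\in\mathcal H$,
\begin{equation}\label{moments}
\E\,p(0)^n\le n!\,\pb\,p_c^{\,n-1},\qquad\Gamma(0)\ge p_c,
\end{equation}
\begin{equation}\label{subg}
\E_*e^{Y}\le\exp\big(\E_*Y+\tfrac12\E Y^2\big).
\end{equation}
\end{lemma}
\begin{proof}
The indicator of $\{\Pi(h)\ge s\}$ is the decreasing limit of $\exp(-j[s-\Pi_{1/j}(h)]_+)$ as $j\to\infty$. By Lemma \ref{prekopa}, $N(s):=\PP(\Pi(h)\ge s)$ is log--concave. Since $N(0)=A$, we get $N(s+t)\le N(s)N(t)/A$ for $s,t\ge0$. Therefore
$$\frac{\E p(0)^{n+1}}{n+1}=\int_0^\infty\!\!\int_0^\infty ns^{n-1}N(s+t)\,ds\,dt\le\frac{\pb}A\,\E p(0)^n,$$
and the moment bound follows by induction. The Cauchy--Schwarz inequality gives $\pb^2\le A\,\E p(0)^2$, that is, $\Gamma(0)\ge p_c$.

By \eqref{CM},
$$\log\E_*e^{tY}-\tfrac12t^2\,\E Y^2=\log\big(\E[\Pi(h+tf_Y)]_+/\pb\big).$$
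The right hand side is concave in $t$ by Lemma \ref{prekopa}. The left hand side vanishes at $t=0$ and has derivative $\E_*Y$ there. This proves \eqref{subg}.
\end{proof}

\subsection*{Decay of the pressure correlation}
The functional $\E_*$ is bounded on $\mathcal H$. So there is $\lambda\in L^2(m)$ such that
\begin{equation}\label{lambda}
\E_*h_F(0)=\int F\lambda\,dm
\end{equation}
for all multipliers $F$. By isotropy, $\lambda$ can be chosen radial, and hence real. Mechanically, $\pb\lambda(\xi)$ is the stiffness of the interface at wave vector $\xi$. Define
\begin{equation}\label{M}
M(r):=\int\min\{1,r^2|\xi|^2\}\,\lambda^2\,dm=\int_0^r2s\int_{|\xi|<1/s}|\xi|^2\lambda^2\,dm\,ds .
\end{equation}
This function is absolutely continuous and non--decreasing, with $M(0)=0$.

\begin{lemma}\label{decay}
For every $r\ge0$ we have $\Gamma(r)\le5\,p_c\,e^{-M(r)/40}$.
\end{lemma}
\begin{proof}
Let $|x|=r$ and $Y=h_\lambda(0)-h_\lambda(x)$. With $J_0$ the Bessel function,
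$$\E_*Y=\tfrac12\E Y^2=\int\big(1-J_0(r|\xi|)\big)\lambda^2\,dm=:D .$$
We have $J_0(t)\le1-t^2/4+t^4/64$ and $|J_0(t)|\le\sqrt{2/(\pi t)}$. So $1-J_0(t)\ge\frac15\min\{1,t^2\}$, and $D\ge M(r)/5$.

Applying \eqref{subg} to $-Y/2$ gives $\E[p(0)\one_{Y\le0}]\le\pb e^{-D/4}$. By the Cauchy--Schwarz and H\"older inequalities and \eqref{moments},
$$\E[p(0)p(x)\one_{Y\le0}]\le\E[p(0)\one_{Y\le0}]^{1/2}\,\E[p(0)p(x)^2]^{1/2}\le\sqrt6\,\pb\,p_c\,e^{-D/8}.$$
Exchanging the roles of $0$ and $x$ gives the same bound on $\{Y\ge0\}$. Since $2\sqrt6<5$, the lemma follows.
\end{proof}

\subsection*{A lower bound for the stiffness}
For $\ell>0$ set
$$W(\ell):=\int_0^\infty\Gamma(r)\min\{1,(\ell/r)^{3/2}\}\,dr .$$
As $\Gamma$ is bounded, $W$ is finite and continuous.

\begin{lemma}\label{stiff}
For $m$--almost every $\xi\ne0$ we have $6e\,\lambda(\xi)\,W(1/|\xi|)\ge1$.
\end{lemma}
\begin{proof}
Fix $\ell>0$ and a rotation invariant Borel set $B\subset\{|\xi|\ge1/\ell\}$ with $b^2:=m(B)>0$. Let $\lambda_B=b^{-2}\int_B\lambda\,dm$. We shall prove that
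\begin{equation}\label{claim}
6e\,\lambda_BW(\ell)\ge1 .
\end{equation}
Since $\lambda$ is radial, this gives $6e\lambda W(\ell)\ge1$ almost everywhere on $\{|\xi|\ge1/\ell\}$. The lemma then follows by letting $\ell$ run through the rationals.

\smallskip
\noindent\underline{Step 1: resampling the wave vectors in $B$.} Write $h_B$ for $h_{\one_B}$, and let $f$ be a copy of $h_B/b$ independent of $h$. For small $\theta>0$ put
$$h^\theta:=h+(\cos\theta-1)h_B+b\sin\theta\,f .$$
Let $u^\theta,p^\theta,g^\theta$ be the corresponding solution, pressure and gap. All these fields are jointly stationary. They are evaluated at $0$ when no argument is shown. Comparing covariances, we see that $(h,h^\theta)$ and $(h^\theta,h)$ have the same law. Hence
\begin{equation}\label{exch}
\E[(p^\theta-p)(h^\theta-h)]=2\,\E[p\,(h-h^\theta)]=2(1-\cos\theta)\,\pb\,b^2\lambda_B .
\end{equation}
Since $pg=p^\theta g^\theta=0$, the left hand side also equals
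$$\E[(p^\theta-p)(u^\theta-u)]+\E[pg^\theta]+\E[p^\theta g].$$
The first of these terms is at least $\|u^\theta-u\|_+^2$. To see this, test $\Lambda(u^\theta-u)=p^\theta-p$ with mollifiers having non--negative Fourier transform, multiply by $(u^\theta-u)(0)$, take expectations and apply Fatou's lemma. Thus $\lambda_B\ge0$, and the field $v^\theta:=(u^\theta-u)/(b\theta)$ satisfies
\begin{equation}\label{vtheta}
\|v^\theta\|_+^2\le\pb\lambda_B,\qquad\E[pg^\theta]\le\theta^2\pb\,b^2\lambda_B .
\end{equation}
On $\{p>0\}$ we have $u^\theta-u=h^\theta-h+g^\theta$. So \eqref{vtheta} implies that $\E[p\,|v^\theta-f|]\to0$ as $\theta\to0$.

\smallskip
\noindent\underline{Step 2: a trial charge on the contact set.} Let $q:=p\,(f^3-3f)$. For a standard normal variable $Z$, three integrations by parts give $\E[(Z^3-3Z)\sin Z]=-\E\cos Z=-e^{-1/2}$. By Step 1 and dominated convergence,
$$\lim_{\theta\to0}\E[q\sin v^\theta]=\E[q\sin f]=-\pb\,e^{-1/2}.$$
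The covariance of $f$ is $\varrho(x)=b^{-2}\int_BJ_0(|x||\xi|)\,dm$, so $|\varrho(x)|\le\min\{1,(\ell/|x|)^{1/2}\}$. Since $z^3-3z$ is the third Hermite polynomial and $f$ is independent of $p$,
$$\E[q(x)q(0)]=6\,\pb\,\Gamma(|x|)\,\varrho(x)^3 .$$
By \eqref{norms}, $\|q\|_-^2\le6\pb\,W(\ell)$. Now \eqref{dual} and \eqref{vtheta} yield
$$\pb^2/e\le\|q\|_-^2\,\sup_\theta\|\sin v^\theta\|_+^2\le6\pb\,W(\ell)\cdot\pb\lambda_B,$$
which is \eqref{claim}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
\underline{Upper bound in $(i)$.} Let $\omega(r)=e^{-M(r)/40}$. This function is non--increasing and at most $1$. By Lemma \ref{decay},
$$W(\ell)\le5p_c\Big(\int_0^\ell\omega\,dr+2\ell\,\omega(\ell)\Big)\le15\,p_c\int_0^\ell\omega\,dr .$$
Moreover $(\int_0^\ell\omega\,dr)^2\le\int_0^\ell2r\,\omega(r)\,dr$. Lemma \ref{stiff}, Fubini's theorem and \eqref{M} now give
\begin{align*}
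\sigma^2=\int|\xi|^2dm&\le(90e\,p_c)^2\int|\xi|^2\lambda^2\int_0^{1/|\xi|}2r\,\omega(r)\,dr\,dm\\
&=(90e\,p_c)^2\int_0^\infty e^{-M(r)/40}M'(r)\,dr\le40\,(90e\,p_c)^2 .
\end{align*}
Hence $\sigma\le1550\,p_c$.

\smallskip
\noindent\underline{Lower bound in $(i)$.} We have to show that
\begin{equation}\label{pc}
p_c\le\pb+440\,\sigma .
\end{equation}
Suppose first that $\sup M\le120$. Apply $\E_*$ to the first inequality in \eqref{LS}. By \eqref{moments}, \eqref{lambda} and the Cauchy--Schwarz inequality,
$$p_c\le\Gamma(0)\le\pb+\int|\xi|\lambda\,dm\le\pb+\sqrt{120}\,\sigma .$$
Otherwise choose $r$ with $M(r)=120$, and let $t=20r$, so that $M(t)\le400\,M(r)$. Apply $\E_*$ to the second inequality in \eqref{LS}. Splitting the integral below at $|y|=r$ and using Lemma \ref{decay}, we obtain
$$p_c\le\Gamma(0)\le\int\varphi_t(y)\Gamma(|y|)\,dy+\sigma\sqrt{M(t)}\le\frac{5p_c}{20}+5e^{-3}p_c+20\sqrt{120}\,\sigma .$$
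Since $5e^{-3}<\frac14$, we get $p_c\le40\sqrt{120}\,\sigma\le440\,\sigma$. This proves \eqref{pc}. Together with \eqref{moments}, it also proves $(iii)$.

\smallskip
\noindent\underline{Proof of $(ii)$.} Let $z=\pb/\sigma$. The variable $Z=-\Lambda h(0)/\sigma$ is standard normal. Put $\Psi(s)=\PP(Z>s)$, so that $1-A_{\rm P}=2\Psi(z)$. By \eqref{LS},
$$0\le p(0)\le\sigma(z-Z)\quad\text{on }\{0\in K\}.$$
In particular $1-A\ge\Psi(z)$. Both $p(0)$ and $\sigma(z-Z)$ have mean $\pb$, so we also get $\E[(z-Z)\one_{0\notin K}]\le0$.

Since $\Psi$ is log--concave, $\Psi(s)\le\Psi(z)e^{-\eta(s-z)}$ for all $s$, where $\eta=-\Psi'(z)/\Psi(z)>0$. With $a=z-1/\eta$ we conclude that
$$\frac{1-A}\eta\le\E[(Z-a)\one_{0\notin K}]\le\int_a^\infty\Psi(s)\,ds\le\frac{e\,\Psi(z)}\eta .\qedhere$$
\end{proof}

\section{Light loads}\label{sec6}
Here we work under the assumptions of Theorem \ref{light}. Multiplying $h$ and $\pb$ by the same constant does not change $K$, so we assume that $\mathcal C(0)=1$. Constants may depend on $m$, but not on $\pb$. Put $\ub:=\E u(0)$. We first show that on large scales $u$ is very close to this deterministic level.

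\begin{lemma}\label{level}
There is $\beta>0$ such that, for $T\ge1$ and $s>0$,
\begin{equation}\label{flat}
\PP\big(|S_Tu(0)-\ub|>s\big)\le2\exp(-cs^2T^{2\beta}).
\end{equation}
Moreover $\ub\to\infty$ as $\pb\to0$, and $\pb\le e^{-c\ub^2}$ for small $\pb$.
\end{lemma}
\begin{proof}
Let $f=f_Y$ with $\E Y^2=1$. Then $|f|\le1$ and $|\nabla f|,|\Lambda f|\le\sigma$. By Young's inequality, for every test function $\psi$,
$$\Big|\int f\psi\Big|^2\le\iint\psi(x)\psi(y)\,\mathcal C(x-y)\,dx\,dy\le\|\mathcal C\|_{L^n}\|\psi\|_{L^{2n/(2n-1)}}^2 .$$
So $\|f\|_{L^{2n}}\le C$, and $f\to0$ at infinity. For $\varepsilon>0$, the set $\Omega=\{|f|>\varepsilon\}$ is open and bounded, and $|\Omega|\le C\varepsilon^{-2n}$. We claim the Kato--type bound
$$|f|\le V:=\varepsilon+\sigma I\one_\Omega .$$
If it failed, one of the functions $\pm f-V$ would have a positive maximum at a point of $\Omega$. At that point $\Lambda(\pm f-V)=\pm\Lambda f-\sigma\le0$, which contradicts \eqref{Lam}.

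Since $\Lambda V\ge0$, Lemma \ref{comparison} gives $|u_{h+tf}-u_h|\le|t|V$ for all real $t$. Also $S_TV\le\varepsilon+\sigma|\Omega|/(2\pi T)$. Taking $\beta=1/(2n+1)$ and $\varepsilon=T^{-\beta}$, we deduce \eqref{flat} from \eqref{conc}.

By $h\le u$, \eqref{rep}, \eqref{mean} and \eqref{flat}, we have $\E[h(0)-\ub]_+\le CT^{-\beta}+\pb T$. The choice $T=\pb^{-1/2}$ shows that $\ub\to\infty$.

Finally, comparison with the barrier gives $u(0)\le\delta_0+\sup(h-\delta_0b_{1/2})$. A union bound over unit squares shows that, for $s>0$, this supremum exceeds $s$ with probability at most
$$Ce^{-cs^2}\sum_{z\in\mathbb Z^2}e^{-c\delta_0^2|z|}\le C\pb^{-4}e^{-cs^2}.$$
Hence $\ub\le C\sqrt{\log(1/\pb)}$ for small $\pb$.
\end{proof}

Next we recall Hertz's solution \cite[Sections 3.4 and 4.2]{Johnson}. Let $w,\kappa>0$, $\zeta\in\R^2$, and
$$Q(y)=w+\zeta\cdot y-\tfrac\kappa2|y|^2,\qquad q(y)=\frac4\pi\Big[\kappa w+\tfrac12|\zeta|^2-|\kappa y-\zeta|^2\Big]_+^{1/2}.$$
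Then $Iq=Q$ on the disc $\supp q$, and $Iq>Q$ outside it. We put $D:=\kappa w-\frac12|\zeta|^2$, so that $q(0)=\frac4\pi[D]_+^{1/2}$.

\begin{lemma}\label{hertz}
Let $q_j\ge0$ be bounded functions supported in a fixed disc, and let $Q_j\to Q$ in $C^2_{loc}$. Assume that $g_j:=Iq_j-Q_j$ vanishes on $\supp q_j$, and is non--negative on discs $B_{R_j}$ with $R_j\to\infty$.
\begin{itemize}
\item[$(i)$] If $D<0$, then $g_j(0)>0$ for large $j$.
\item[$(ii)$] If $D>0$, then $g_j(0)=0$ for large $j$, and $q_j\to q$ in $L^\infty$ near $0$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $Iq_j\le Iq+o(1)$ on $\supp q_j$, and $Iq\le Iq_j+o(1)$ on $\supp q$. By the domination principle, $Iq_j\to Iq$ uniformly in $\R^2$. This proves $(i)$.

Let $D>0$. Choose $r,a>0$ with $q\ge3a$ on $B_r$. Take $\chi\in C_c^\infty(B_r)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3r/4}$. Then $\chi g_j\to0$ uniformly. In $B_{r/2}$,
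\begin{equation}\label{local}
\Lambda(\chi g_j)=q_j-F_j,\qquad F_j:=\Lambda\big(\chi Q_j+(1-\chi)Iq_j\big)\to q\quad\text{uniformly}.
\end{equation}
Fix a non--zero $\psi\in C^\infty_c(B_{r/4})$ with $0\le\psi\le\psi(0)$ and $|\Lambda\psi|\le a$. Take $j$ so large that $\chi g_j<\psi(0)$ everywhere and $F_j\ge2a$ in $B_{r/2}$.

Suppose that $g_j(x)>0$ for some $x\in B_{r/4}$. Then the maximum of $\chi g_j+\psi(\cdot-x)$ exceeds $\psi(0)$, so it is attained at a point of $B_{r/2}\cap\{g_j>0\}$. Near that point $q_j=0$. Hence the function is $C^2$ there, and its half Laplacian is at most $-a$. This is impossible at a maximum. So $g_j=0$ in $B_{r/4}$. By \eqref{Lam}, $\Lambda(\chi g_j)\to0$ uniformly in $B_{r/8}$, and \eqref{local} gives $(ii)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{light}}]
Let $T=e^{\varepsilon\ub^2}$, with a small fixed $\varepsilon>0$. By Lemma \ref{level}, $\pb T\le e^{-c\ub^2}$ for small $\pb$. Let
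$$\mathcal E:=\{h(0)>\ub-\ub^{-2}\},$$
and write $\PP'$, $\E'$ for probability and expectation conditioned on $\mathcal E$. Note that $\PP(\mathcal E)\ge c\,\ub^{-1}e^{-\ub^2/2}$.

\smallskip
\noindent\underline{Step 1: contact occurs only at high points.} If $y\in K$, then $h(y)\ge S_Tu(y)-\pb T$ by \eqref{rep}. So \eqref{flat} gives
\begin{equation}\label{high}
\PP\big(y\in K,\ h(y)\le\ub-\ub^{-2}\big)\le2\exp(-c\,\ub^{-4}T^{2\beta})=o(e^{-\ub^2}).
\end{equation}
By isotropy, $\varrho_0:=\sup_{|y|\ge1}|\mathcal C(y)|<1$. For $|y|\ge1$, the sum $h(0)+h(y)$ exceeds $2(\ub-1)$ with probability at most $\exp(-(\ub-1)^2/(1+\varrho_0))$. Together with \eqref{high}, this gives
\begin{equation}\label{far}
\sup_{|y|\ge1}\PP'(y\in K)\le Ce^{-c_1\ub^2},
\end{equation}
where $c_1>0$ does not depend on $\varepsilon$.

\smallskip
\noindent\underline{Step 2: distant contacts are negligible.} Let $p_1=p\one_{B_1}$. By \eqref{rep} and \eqref{phi},
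$$u=\ub+Ip_1+e_1+e_2,$$
where
$$e_1:=S_Tu-\ub-\pb T-\frac1{2\pi\sqrt{T^2+|\cdot|^2}}*p_1,\qquad e_2:=T\varphi_T*(p-p_1)\ge0 .$$
If a random variable satisfies $\|Z\|_{L^k(\PP)}\le L\sqrt k$ for all $k\ge2$, then H\"older's inequality with $k=\ub^2$ gives $(\E'Z^2)^{1/2}\le CL\ub$. This applies to $p(y)$ with $L=C$, by \eqref{LS}. It applies to $S_{T-1}u(y)-\ub$ with $L=CT^{-\beta}$, by \eqref{flat}. Writing $S_T=S_1S_{T-1}$, we deduce that
$$\E'\|e_1\|_{C^2(B_1)}\le C\ub\,T^{-\beta}+\pb T+C\ub\,T^{-1}.$$
For $|y|\ge\frac12$, the derivatives of $T\varphi_T(y)$ of order at most $2$ are bounded by $CT^2|y|^{-3}$. So \eqref{far} gives
$$\E'\|e_2\|_{C^2(B_{1/2})}\le CT^2\sup_{|y|\ge1}\E'p(y)\le CT^2\,\ub\,e^{-c_1\ub^2/2}.$$
If $\varepsilon<c_1/4$, both expectations are $o(1/\ub)$.

\smallskip
\noindent\underline{Step 3: the local limit.} Write $h=h(0)\,\mathcal C+h^\perp$. The field $h^\perp$ is independent of $h(0)$, vanishes at $0$, and has gradient $\zeta:=\nabla h(0)$ there. Under $\PP'$, the variable $\ub(h(0)-\ub)$ converges in law to a standard exponential variable $w$.

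Take any sequence $\pb\to0$. We couple the conditioned fields so that $h^\perp$ is fixed and this convergence is almost sure. Along a subsequence, the two norms in Step 2 are then almost surely $o(1/\ub)$. Since $D^2\mathcal C(0)=-\frac{\sigma^2}2\,\mathrm{Id}$, almost surely
$$\ub\,(h-\ub-e_1-e_2)(\cdot/\ub)\longrightarrow Q\quad\text{in }C^2_{loc},\qquad\text{with }\kappa=\sigma^2/2 .$$
On $B_1$ we have $u\ge\ub-o(1/\ub)$ and $\mathcal C(x)\le1-c|x|^2$. The second bound gives
$$h(x)-\ub\le O(1/\ub)+O(|x|)-c\,\ub|x|^2\quad\text{on }B_1 .$$
Therefore $K\cap B_1\subset B_{R/\ub}$, for a random $R$ which does not depend on $\pb$.

We may now apply Lemma \ref{hertz} to the functions $p_1(\cdot/\ub)$. Almost surely $D\ne0$. So, by Lemma \ref{hertz} and Proposition \ref{pressure},
$$\one_{0\in K}\to\one_{D>0},\qquad p(0)\to\tfrac4\pi[D]_+^{1/2}.$$
As the sequence was arbitrary, both limits hold in law under $\PP'$ as $\pb\to0$.

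\smallskip
\noindent\underline{Step 4: conclusion.} We have $D=\frac{\sigma^2}2(w-w')$, where $w'=|\zeta|^2/\sigma^2$ is standard exponential and independent of $w$. So $\PP(D>0)=\frac12$, and given $D>0$ the variable $w-w'$ is again standard exponential. By \eqref{high} with $y=0$,
$$A=\big(\tfrac12+o(1)\big)\PP(\mathcal E).$$
Theorem \ref{main}$(iii)$ now gives $\E p(0)^2\le C\,\PP(\mathcal E)$. Hence $p(0)$ is uniformly integrable under $\PP'$. By \eqref{high} and the Cauchy--Schwarz inequality, we also have $\E[p(0)\one_{\mathcal E^c}]=o(\PP(\mathcal E))$. Therefore
$$\frac{\pb}A\longrightarrow\frac4\pi\,\E\big[\sqrt D\mid D>0\big]=\frac4\pi\cdot\frac\sigma{\sqrt2}\cdot\frac{\sqrt\pi}2=\sqrt{\frac2\pi}\,\sigma .\qedhere$$
\end{proof}

\section{Fractal surfaces}\label{sec7}
Assume now that $m$ has a density comparable to $\jb\xi^{-2-2H}$, and fix $\pb>0$ and $\gamma\in(0,H)$. Then $\E|h(z)-h(0)|^2\le C|z|^{2H}$. By Kolmogorov's criterion and stationarity, $h\in X$ almost surely, and
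$$L:=\|h\|+\sup_{0<|z|\le1}|z|^{-\gamma}\|\tau_zh-h\|$$
has all moments. By \eqref{lip}, the functions $u$ and $g$ are $\gamma$--H\"older on each disc $B_R$, with constant at most $C_R(1+L)^2$.

\begin{proof}[\textbf{Proof of Theorem \ref{fractal}}]
Fix $\psi\in C_c^\infty(B_3)$ with $0\le\psi\le1$ and $\psi=1$ on $B_2$.

\smallskip
\noindent\underline{Lower bound.} Test \eqref{P} with $\psi((\cdot-x)/r)$, where $r\le1$. By \eqref{bump},
\begin{equation}\label{frostman}
p(B_r(x))\le C\pb r^2+\frac Cr\int|u(y)-u(x)|\,\jb{(y-x)/r}^{-3}dy=O(r^{1+\gamma}),
\end{equation}
locally uniformly in $x$. Moreover $p\ne0$, since otherwise \eqref{rep} would give $S_tu(0)=u(0)+\pb t$ for all $t$, which is impossible for $u\in X$. As $p$ is supported in $K$, the mass distribution principle gives $\dim K\ge1+\gamma$. Now let $\gamma\uparrow H$.

\smallskip
\noindent\underline{Upper bound.} It suffices to prove that, for every $\varepsilon>0$,
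\begin{equation}\label{hit}
\PP(K\cap B_r\ne\emptyset)\le C_\varepsilon r^{1-H-\varepsilon},\qquad0<r\le1 .
\end{equation}
Indeed, the expected number of dyadic squares of side $r$ in a unit square which meet $K$ is then $O(r^{-1-H-\varepsilon})$. Markov's inequality and the Borel--Cantelli lemma give $\dim K\le1+H$.

Let $f=r^H\psi(\cdot/r)$. Then $f=f_Y$ for some $Y\in\mathcal H$ with
\begin{equation}\label{cost}
\E Y^2\le C\int|\hat f(\xi)|^2\jb\xi^{2+2H}d\xi\le C .
\end{equation}
Let $\tilde u$ and $\tilde p$ be the solution and the pressure for $h+f$. The potential $V=I(\tilde p\one_{B_{3r}})$ is continuous, because \eqref{frostman} also holds for $\tilde p$. The measure $\Lambda(\tilde u-V)+\pb=\tilde p\one_{\R^2\setminus B_{3r}}$ is supported in $\{\tilde u=h\}$, where $\tilde u-V\le h$. So Lemma \ref{comparison} gives
\begin{equation}\label{lift}
\tilde u-u\le V .
\end{equation}

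Fix a small $\eta>0$. Outside an event of probability $O(r)$, the $\gamma$--H\"older constant of $g$ on $B_2$ is at most $r^{-\eta}$. Assume this, and let $x_0\in K\cap B_r$. Put $\rho=(r^{H+\eta}/2)^{1/\gamma}\le r$. On $B_\rho(x_0)$ we have $g\le r^H/2$ and $f=r^H$, so that $\tilde u-u\ge f-g\ge r^H/2$. The average of $V$ over this disc is at most $\tilde p(B_{3r})/(\pi\rho)$. Hence \eqref{lift} implies that $\tilde p(B_{3r})\ge\rho r^H$.

By \eqref{CM}, \eqref{cost}, H\"older's inequality and \eqref{mean},
$$\PP\big(\tilde p(B_{3r})\ge\rho r^H\big)\le C_\eta\,\PP\big(p(B_{3r})\ge\rho r^H\big)^{1-\eta}\le C_\eta\big(r^{2-H}/\rho\big)^{1-\eta}.$$
Taking $\eta$ small and $\gamma$ close to $H$, we obtain \eqref{hit}.
\end{proof}

\end{document}
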